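\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Commuting parent Hamiltonians for locally gapped frustration-free lattice systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider frustration-free Hamiltonians of finite range on a lattice of arbitrary dimension whose restrictions to subregions have a spectral gap. We prove that the ground-state space of such a Hamiltonian is \emph{exactly} the common kernel of a family of mutually commuting projections with exponentially decaying tails. The bounds are uniform in the size of the system, and internal symmetries are preserved. The main tool is a quadratically convergent iteration that turns almost commuting local projections, on any graph of bounded degree, into commuting quasi-local ones. It also rounds almost commuting Hamiltonians of bounded degree, of any locality and local dimension, with the optimal error $O(\sqrt{\eps})$ per term.
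\end{abstract}

\section{Introduction: Setting and Results}

This paper concerns the question of which gapped ground states are ground states of a sum of commuting local projections. Hamiltonians of this kind, such as the toric code and the string-net models, are the standard solvable representatives of topological phases. Zhang, Levin and Bachmann \cite{ZLB} allowed the projections to have rapidly decaying tails, and conjectured that the resulting models realize precisely those two-dimensional phases that admit gapped boundaries. The existence half of this conjecture asks one to produce exact commutation relations from spectral information alone. We prove it for \emph{frustration-free} systems, with gapped boundaries understood to mean that the restrictions of the Hamiltonian to subregions are gapped. The result holds in every dimension. It reproduces the ground-state space itself, not only its phase, and it needs neither translation invariance nor local indistinguishability of ground states.

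Commuting parent Hamiltonians have been constructed before when an exact structure is available. In two dimensions, Kim, Lin, Ranard and Shi \cite{KLRS} obtain them for states that satisfy the entanglement bootstrap axioms exactly. In one dimension, matrix product states can be deformed into ground states of commuting models \cite{SPC}, and quasi-adiabatic continuation \cite{HW} carries the commuting terms back along the deformation. Neither argument applies to a general gapped frustration-free model in two or more dimensions.

Our proof goes through a second problem, which is to round almost commuting local operators to commuting ones. Chao, Reichardt, Sutherland and Vidick \cite{CRSV} round $n$ projections with commutators of size $\eps$, with an error $O(n\eps)$ and no control of locality. Arad \cite{Ar} treats two-body projections by a compactness argument. Faisal, Natarajan and Poremba \cite{FNP} pose the problem for general local Hamiltonians and solve it for two-body qubit terms, with error $O(\eps^{1/3})$. Their theorem keeps the supports fixed and needs no bound on the degree. We assume bounded degree and allow exponential tails. In return, we can treat every locality and every local dimension, with the optimal power of $\eps$.

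The method is to average over ordered products of reflections and to iterate. Quadratic convergence of averaging is the mechanism in the work of Grove, Karcher and Ruh \cite{GKR} and of Kazhdan \cite{Ka} on approximate representations. Their theorems do not apply here, because the defect of our approximate representation is extensive and is not small in operator norm. We control it by norms on terms attached to connected sets, as is done in iterative block-diagonalization schemes; see \cite{BHM}, \cite{FP}.

\subsection{A class of frustration-free lattice systems}

Let $\Lambda$ be a finite box in $\mathbb{Z}^d$, or a discrete $d$-dimensional torus, with the $\ell^\infty$-distance. Each site carries a Hilbert space of arbitrary finite dimension. (Dimension one is allowed, so other shapes are included.) We consider Hamiltonians
\begin{equation}\label{H}
H=\sum_j h_j\,,\qquad \ker H\neq\{0\}\,,
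\end{equation}
where $h_j$ is an orthogonal projection supported on a nonempty set $X_j\subset\Lambda$. We fix integers $r,g\geq1$ and assume that
\begin{equation}\label{range}
\text{each $X_j$ has diameter at most $r$ and meets $X_i$ for at most $g$ indices $i\neq j$.}
\end{equation}
For $X\subset\Lambda$, let $H_X:=\sum_{X_j\subset X}h_j$, and let $\Pi_X$ be the projection onto $\ker H_X$.

Given an integer $\ell\geq 1$, we cut each side of $\Lambda$ into intervals containing between $\ell$ and $2\ell$ sites. A side with fewer than $\ell$ sites is left uncut. The products of these intervals are called \emph{cells}. Let $\Delta_d$ be the constant of Lemma \ref{cover}, which depends only on $d$. The \emph{local gap} $\gamma_\ell$ is the largest number in $(0,1]$ such that
\begin{equation}\label{localgap}
H_X\geq\gamma_\ell\,(1-\Pi_X)\qquad\text{for every union $X$ of at most $\Delta_d$ cells.}
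\end{equation}

A lower bound on $\gamma_\ell$ independent of $\ell$ and $\Lambda$ holds for the AKLT chain \cite{AKLT} and for parent Hamiltonians of injective matrix product states \cite{FNW}. In any dimension, it holds for every model satisfying the anticommutator criterion of \cite{FNW}, because that criterion passes to partial sums of the Hamiltonian. The decorated hexagonal AKLT models, with terms grouped as in \cite{ALLNY}, are two-dimensional examples.

\subsection{Main result}

The following theorem is proved at the end of Sect.~\ref{induction}. A set $S$ of indices of regions is called \emph{connected} if it is connected in the graph in which intersecting regions are adjacent.

\begin{mainthm}
For all $d,r,g$ and $\kappa>0$ there is a constant $K$ with the following property. Let $H$ satisfy (\ref{H}) and (\ref{range}), and suppose that
\begin{equation}\label{hyp}
\gamma_\ell\geq K\ell^{-2}
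\end{equation}
for one value of $\ell$. Then there are regions $A_v\subset\Lambda$, $v\in V$, each of diameter at most $\Delta_d\,\ell$ and meeting at most $\Delta_d$ others, and orthogonal projections $q_v$, such that:
\begin{enumerate}
\item[(i)] The $q_v$ commute with one another, and $\widehat H:=\sum_{v}q_v$ satisfies $\ker\widehat H=\ker H$.
\item[(ii)] For every $v$,
\begin{equation}\label{tails}
q_v=1-\Pi_{A_v}+\sum_{S\ni v}q_{v,S}\,,\qquad \sum_{S\ni v}e^{\kappa|S|}\,\|q_{v,S}\|\leq\frac12\,,
\end{equation}
where $S$ runs over connected subsets of $V$, and $q_{v,S}$ is self-adjoint and supported on $\bigcup_{u\in S}A_u$.
\item[(iii)] A unitary or anti-unitary operator that commutes with every $h_j$ commutes with every $q_v$ and every $q_{v,S}$.
\item[(iv)] For $0\leq s\leq1$, the Hamiltonian $(1-s)H+s\widehat H$ has ground-state space $\ker H$ and a spectral gap of at least $\gamma_\ell/(2\Delta_d+2)$.
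\end{enumerate}
\end{mainthm}

The constants do not depend on $\Lambda$ or on the dimensions of the on-site spaces. If the local gaps are bounded below uniformly, then (\ref{hyp}) holds for an $\ell$ independent of $\Lambda$. The terms in (\ref{tails}) then decay exponentially in both the diameter and the \emph{volume} of their support.

\begin{rem}
Exponential decay cannot be replaced by any faster decay, and the power $\ell^{-2}$ in (\ref{hyp}) cannot be improved; see Sect.~\ref{sharp}. The hypothesis involves regions that need not be boxes, and it is more than a gap of $H$ alone. We make no claim about frustrated Hamiltonians, or about the converse half of the conjecture in \cite{ZLB}.
\end{rem}

In Sect.~\ref{formal} we define the iteration, and we show that the projections $1-\Pi_{A_v}$ almost commute. Convergence is proved in Sect.~\ref{induction}; the outcome is a rounding theorem for projections, Theorem \ref{rounding}. In Sect.~\ref{applications} we treat almost commuting Hamiltonians and two spin chains. Three auxiliary lemmas are proved in Appendix~\ref{app}.

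\medskip\noindent\textbf{Notation}

\smallskip\noindent
1) Hilbert spaces are finite-dimensional, projections are orthogonal, and $\|O\|$ is the operator norm.

\smallskip\noindent
2) For $x\in\mathbb{Z}_2^n$, we write $x_{>v}$ for the vector obtained by setting all coordinates $x_u$ with $u\leq v$ to zero; $x_{<v}$ and $x_{\leq v}$ are defined similarly. The unit vectors are $e_v$, and $\E$ is the uniform average over $x$.

\section{Averaging over ordered products of reflections}\label{formal}

Let $V$ be the vertex set of a finite graph of degree at most $\Delta$, with $\Delta\geq1$. Let $p_v$, $v\in V$, be projections such that
\begin{equation}\label{graph}
[p_u,p_v]=0\qquad\text{unless $u$ and $v$ are adjacent.}
\end{equation}
We choose a proper coloring of the graph with $\Delta+1$ colors. We then number the vertices, $V=\{1,\dots,n\}$, so that each color class is an interval.

\subsection{The iteration step: Definitions and algebraic identities}\label{step}

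A \emph{reflection} is a self-adjoint unitary. The iteration starts from the reflections $1-2p_v$. For an arbitrary family $Z=(Z_v)_{v\in V}$ of reflections and $x\in\mathbb{Z}_2^n$, we define
\begin{align}
U(x)&:=Z_1^{x_1}Z_2^{x_2}\cdots Z_n^{x_n}\,,\label{U}\\
R_v(x)&:=U(x)^*\,U(x+e_v)=U(x_{>v})^*\,Z_v\,U(x_{>v})\,.\label{R}
\end{align}
Thus $R_v(x)$ is a reflection that depends only on $x_{>v}$. If the $Z_v$ commute, it equals $Z_v$. We set
\begin{equation}
a_v:=\E\,R_v(x)\,,\qquad \delta_v(x):=R_v(x)-a_v\,,\qquad b_v:=1-a_v^2\,.
\end{equation}
The next lemma says that the $a_v$ are commuting reflections up to errors of \emph{second} order in the fluctuations $\delta_v$.

\begin{lem}\label{identity}
For all $u,v\in V$,
\begin{equation}\label{key}
b_v=\E\,\delta_v(x)^2\,,\qquad [a_u,a_v]=-\E\,[\delta_u(x),\delta_v(x)]\,.
\end{equation}
\end{lem}

\begin{proof}
The first identity follows from $R_v(x)^2=1$ and $\E\,\delta_v(x)=0$. For the second, we may assume that $v<u$. By (\ref{R}),
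\[
R_v(x)\,R_u(x+e_v)=U(x)^*\,U(x+e_u+e_v)=R_u(x)\,R_v(x+e_u)\,.
\]
The operator $R_u(x)$ depends neither on $x_v$ nor on $x_u$. We average over $x$, substituting $x\to x+e_u$ on the right side. This gives $\E\,[R_u(x),R_v(x)]=0$. Inserting $R=a+\delta$ completes the proof.
\end{proof}

The right side of the second identity is again a commutator. For this reason, distant pairs $u,v$ will contribute little, and no factor of $n$ will appear.

\begin{defn}
If $\|b_v\|<1$ for all $v$, the next family $Z'$ of reflections is
\begin{equation}\label{Zprime}
Z'_v:=\operatorname{sign}(a_v)=a_v(1-b_v)^{-1/2}=\sum_{k\geq0}c_k\,a_v\,b_v^k\,,
\end{equation}
where $c_0=1$ and $0<c_k\leq1$.
\end{defn}

\begin{rem}\label{triangular}
The step is triangular: $Z_v'$ is built from the $Z_u$ with $u\geq v$. If $Z_u\psi=\psi$ for all $u\geq v$, then $R_u(x)\psi=\psi$ and $a_u\psi=\psi$ for these $u$. Hence $Z'_u\psi=\psi$ for all $u\geq v$.
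\end{rem}

\subsection{Majorants}\label{majorants}

A \emph{cluster} is a nonempty connected subset $S$ of $V$. Let $\A_S$ be the real algebra generated by $1$ and the \emph{original} projections $p_v$, $v\in S$. It is closed under taking adjoints, and it stays fixed throughout the iteration. By (\ref{graph}), $\A_S$ and $\A_T$ commute if $S$ and $T$ are clusters whose union is not a cluster.

A \emph{weight} is a function $m$ from clusters to $[0,\infty)$. We write
\begin{equation}
O\prec m\qquad\text{if}\qquad O=\sum_S O_S\,,\quad O_S\in\A_S\,,\quad\|O_S\|\leq m(S)\,.
\end{equation}
This relation is compatible with sums, averages, adjoints and convergent series of weights. For $\kappa\geq0$ we define
\begin{equation}
\|m\|_\kappa:=\max_{u\in V}\sum_{S\ni u}e^{\kappa|S|}m(S)\,,\qquad (m*m')(S):=\sum_{T\cup T'=S}m(T)\,m'(T')\,,
\end{equation}
where $S,T,T'$ are clusters.

A weight is \emph{rooted at} $v$ if it vanishes on all clusters that do not contain $v$. In that case $\|m\|_\kappa=\sum_Se^{\kappa|S|}m(S)$, and $O\prec m$ implies $\|O\|\leq\|m\|_\kappa$. Every root of $m$ or of $m'$ is a root of $m*m'$. The product $*$ is commutative. On weights rooted at $v$ it is also associative, and its unit is the indicator function of the cluster $\{v\}$. Powers of a rooted weight refer to this product. For a family of weights $m_v$ rooted at $v$, we always write $m:=\sum_vm_v$.

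If $O\prec m$ and $O'\prec m'$, then multiplying out the expansions gives
\begin{equation}\label{rules}
[O,O']\prec2\,m*m'\,,\qquad\text{and}\qquad OO'\prec m*m'\ \text{ if $m,m'$ have a common root.}
\end{equation}
For $0<\sigma\leq\min\{1,\kappa\}$, we put
\begin{equation}\label{L}
L:=2(\Delta+1)/\sigma\,.
\end{equation}
Lemma \ref{products} gives, for arbitrary weights $m,m'$,
\begin{equation}\label{bilinear}
\|m*m'\|_{\kappa-\sigma}\leq L\,\|m\|_\kappa\|m'\|_\kappa\,,
\end{equation}
and, for families $m_v,m'_v$ rooted at $v$,
\begin{equation}\label{rooted}
\|m_v*m'_v\|_\kappa\leq\|m_v\|_\kappa\|m'_v\|_\kappa\,,\qquad\Big\|\sum_vm_v*m'_v\Big\|_\kappa\leq2\,\|m\|_\kappa\|m'\|_\kappa\,.
\end{equation}

\subsection{Almost commuting block projections}\label{blocks}

We now explain how the Hamiltonian (\ref{H}) gives rise to the situation (\ref{graph}). Lemma \ref{cover} provides regions $A_v$, $v\in V$, which are unions of cells and have the following properties.
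\begin{enumerate}
\item[(C1)] Every subset of $\Lambda$ of diameter at most $\ell$ lies in some $A_v$.
\item[(C2)] $\dist(A_u\setminus A_v,\,A_v\setminus A_u)>\ell$ for all $u,v$. (The distance to the empty set is infinite.)
\item[(C3)] Each $A_v$ has at most $\Delta_d/2$ cells, has diameter at most $\Delta_d\,\ell$, and meets at most $\Delta_d$ other regions.
\end{enumerate}
We declare $u\neq v$ adjacent if $A_u\cap A_v\neq\emptyset$, and we set
\begin{equation}\label{pv}
p_v:=1-\Pi_{A_v}\,,\qquad \eps:=\frac{8g^2(g+1)^2r^2}{\gamma_\ell\,\ell^2}\,.
\end{equation}
Then (\ref{graph}) holds with $\Delta=\Delta_d$.

We use the detectability lemma in the form proved in \cite{AAV}. Suppose that each projection in a family $(h_j)$ commutes with all but at most $g$ others, and that $\sum_jh_j\geq\gamma$ on the orthogonal complement of its kernel. Then, for $\psi$ in that complement and any order of the factors,
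\begin{equation}\label{DL}
\Big\|\prod_j(1-h_j)\,\psi\Big\|^2\leq(1+\gamma/g^2)^{-1}\,\|\psi\|^2\,.
\end{equation}
The argument leading to (\ref{angle}) below is known, see \cite{GH}, \cite{KL}, \cite{An}. The passage from there to (\ref{subgap}) is due to \cite{FNW}.

\begin{lem}\label{block}
Assume that $\ell\geq2(g+1)r$. Then $\|[p_u,p_v]\|\leq\eps$ for all $u,v$. Moreover, for every $W\subset V$,
\begin{equation}\label{subgap}
\Big(\sum_{v\in W}p_v\Big)^2\geq(1-\Delta_d\,\eps)\sum_{v\in W}p_v\,.
\end{equation}
\end{lem}

\begin{proof}
Put $A=A_u$, $B=A_v$ and $X=A\cup B$. By (C2), every $X_j\subset X$ lies in $A$ or in $B$. Thus $\Pi_X$ projects onto the intersection of the ranges of $\Pi_A$ and $\Pi_B$. We first show that
\begin{equation}\label{angle}
\|\Pi_A\Pi_B-\Pi_X\|\leq\eps\,.
\end{equation}
Split the terms of $H_X$ into $g+1$ layers, each consisting of terms with disjoint supports. Let $D$ be the product of the factors $1-h_j$, taken layer by layer, and let
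\[
k:=\Big\lfloor\frac{\ell}{2(g+1)r}\Big\rfloor\geq\frac{\ell}{4(g+1)r}\,.
\]
We claim that
\begin{equation}\label{absorb}
\Pi_A(D^*D)^{k'}\Pi_B=\Pi_A\Pi_B\qquad\text{for }0\leq k'\leq k\,.
\end{equation}
There are at most $\ell/r$ layers in $(D^*D)^{k'}$. Call a factor $1-h_j$ in the $i$-th layer from the right \emph{distant} if $\dist(X_j,A\setminus B)>(i-1)r$. Any other factor of that layer has its whole support within distance $ir$ of $A\setminus B$. A distant factor is therefore supported in $B$, and it commutes with the non-distant factors of all earlier layers. Proceeding from the right, we absorb all distant factors into $\Pi_B$. The remaining factors are supported within distance $\ell$ of $A\setminus B$. By (C2), they are supported in $A$, and we absorb them into $\Pi_A$. This proves (\ref{absorb}).

The operator $D^*D$ is the identity on the range of $\Pi_X$. By (C3), (\ref{localgap}) and (\ref{DL}), its spectrum on the complement lies in $[0,\lambda]$, where $\lambda=(1+\gamma_\ell/g^2)^{-1}$. Let $T_k$ be the Chebyshev polynomial of degree $k$, and let $Q(t):=T_k(2t/\lambda-1)/T_k(2/\lambda-1)$. Then $Q(1)=1$. Using (\ref{absorb}) and the inequality $T_k(1+y)\geq1+k^2y$ for $y\geq0$, we get
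\[
\|\Pi_A\Pi_B-\Pi_X\|=\big\|\Pi_A\big(Q(D^*D)-\Pi_X\big)\Pi_B\big\|\leq\frac{1}{T_k(1+2\gamma_\ell/g^2)}\leq\frac{g^2}{2k^2\gamma_\ell}\leq\eps\,.
\]

By Jordan's lemma, the Hilbert space is an orthogonal sum of subspaces of dimension one or two that are invariant and irreducible for the pair $p_u,p_v$. On a two-dimensional subspace, $\Pi_X$ vanishes, and $p_u,p_v$ project onto lines at an angle $\theta\in(0,\pi/2)$. By (\ref{angle}), $\cos\theta\leq\eps$. There the commutator has norm $\cos\theta\sin\theta\leq\eps$, and $p_u+p_v$ has eigenvalues $1\pm\cos\theta$. On the one-dimensional subspaces, $p_u$ and $p_v$ commute. It follows that $\|[p_u,p_v]\|\leq\eps$ and
\[
p_up_v+p_vp_u\geq-\eps\,(p_u+p_v)\,.
\]
For non-adjacent $u,v$ the left side is nonnegative. Expanding the square in (\ref{subgap}) completes the proof.
\end{proof}

\section{Inductive control of the iteration, and the commuting Hamiltonian}\label{induction}

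We return to an arbitrary family of projections satisfying (\ref{graph}). Conjugation by $U(x)$ is not close to the identity, and it may multiply the size of a cluster by a constant. A loss of this kind in every step would destroy exponential decay. We avoid it by building the conjugation into the induction hypothesis.

\begin{defn}
Let $Z$ be a family of reflections, with $U$ as in (\ref{U}). We write
\[
O\preceq m\qquad\text{if}\qquad U(y)\,O\,U(y)^*\prec m\quad\text{for all }y\in\mathbb{Z}_2^n\,.
\]
We say that $Z$ is \emph{controlled} by weights $z_v$ and $f_{uv}$ if $z_v$ is rooted at $v$, $f_{uv}$ is rooted at both $u$ and $v$, and
\[
Z_v\preceq z_v\,,\qquad[Z_u,Z_v]\preceq f_{uv}\,.
\]
We put $f_v:=\sum_uf_{uv}$.
\end{defn}

The rules (\ref{rules}) also hold for $\preceq$. Taking $y=0$ shows that $O\preceq m$ implies $O\prec m$.

\subsection{Estimates for one step}

\begin{lem}\label{onestep}
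There is a numerical constant $c\geq1$ such that the following holds. Let $0<\sigma\leq\min\{1,\kappa/7\}$ and $M\geq e^\kappa$, and put $\Gamma:=c\,(LM)^8$, with $L$ as in (\ref{L}). Suppose that $Z$ is controlled by weights satisfying
\[
\|z\|_\kappa\leq M\,,\qquad\|f\|_\kappa\leq\eta\,,\qquad\Gamma\eta\leq1\,.
\]
Then $Z'$ is well defined. With $\kappa':=\kappa-7\sigma$, it is controlled by weights satisfying
\begin{equation}\label{newbounds}
\|z'\|_{\kappa'}\leq4M\,,\qquad\|f'\|_{\kappa'}\leq\Gamma\eta^2\,,\qquad\|f'_v\|_{\kappa'}\leq\Gamma\eta\,\|f_v\|_\kappa\,.
\end{equation}
Moreover, $Z'_v-Z_v\prec t_v$, where $t_v$ is rooted at $v$ and $\|t_v\|_{\kappa'}\leq\Gamma\|f_v\|_\kappa$.
\end{lem}

\begin{proof}
Since $L,M\geq1$, each smallness condition used below follows from $\Gamma\eta\leq1$ when $c$ is large enough. Throughout the proof, $\preceq$ refers to the family $Z$.

\medskip\noindent\emph{Step 1: The fluctuations of $R_v$.}

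Let $D_{uv}:=Z_uZ_vZ_u-Z_v=[Z_u,Z_v]Z_u$. By (\ref{rules}), $D_{uv}\preceq z_u*f_{uv}\leq z*f_{uv}$. Removing the conjugations in (\ref{R}) one at a time, from the inside, we obtain
\begin{equation}\label{telescope}
R_v(x)-Z_v=\sum_{u>v,\ x_u=1}U(x_{>u})^*\,D_{uv}\,U(x_{>u})\,.
\end{equation}
To conjugate this by $U(y)$, we must compare $U(y)U(x)^*$ with $U(x+y)$. Define the unitaries
\[
G_v(y):=U(y)\,Z_v\,U(y+e_v)^*=U(y)\,Z_vR_v(y)\,U(y)^*\,.
\]
We use (\ref{telescope}) with $x=y$, and the identity $U(y)U(y_{>u})^*=U(y_{\leq u})$. This gives
\[
G_v(y)-1=U(y)Z_vU(y)^*\sum_{u>v,\ y_u=1}U(y_{\leq u})\,D_{uv}\,U(y_{\leq u})^*\ \prec\ w_v:=z*(z*f_v)\,.
\]
The weight $w_v$ is rooted at $v$ and does not depend on $y$. By (\ref{bilinear}), $\|w\|_{\kappa-2\sigma}\leq(LM)^2\eta\leq1/(4L)$.

Repeated use of $U(y)Z_v=G_v(y)U(y+e_v)$ gives
\[
U(y)\,U(x)^*=U(y)\,Z_n^{x_n}\cdots Z_1^{x_1}=G_n\cdots G_1\;U(x+y)\,,
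\]
where each $G_v$ is either $1$ or $G_v(y')$ for some $y'$. Let $\T$ be the map that Lemma \ref{circuit} associates with the weights $w_v$ and this order of factors. It does not depend on $x$ or $y$. Each term of (\ref{telescope}), conjugated by $U(y)$, is then majorized by $\T(z*f_{uv})$. Therefore
\begin{equation}\label{m}
R_v(x)-Z_v\preceq m_v:=\T(z*f_v)\qquad\text{for all }x\,.
\end{equation}
For the rest of the proof we abbreviate $|\cdot|:=\|\cdot\|_{\kappa-3\sigma}$. By linearity of $\T$,
\begin{equation}\label{mbound}
|m_v|\leq2LM\,\|f_v\|_\kappa\,,\qquad|m|\leq\mu:=2LM\eta\,.
\end{equation}

\noindent\emph{Step 2: The new reflections.}

Averaging (\ref{m}) and using Lemma \ref{identity}, we find
\[
a_v-Z_v\preceq m_v\,,\quad\ \delta_v(x)\preceq2m_v\,,\quad\ a_v\preceq\alpha_v:=z_v+m_v\,,\quad\ b_v\preceq\beta_v:=4\,m_v*m_v\,.
\]
We have $|\alpha|\leq2M$. By (\ref{rooted}),
\begin{equation}\label{beta}
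|\beta_v|\leq4\mu\,|m_v|\,,\qquad|\beta|\leq8\mu^2\leq\tfrac14\,,\qquad\Big|\sum_v\beta_v^k\Big|\leq2^{1-k}\,|\beta|\quad(k\geq1)\,.
\end{equation}
In particular $\|b_v\|\leq1/4$, so $Z'_v$ is defined. By (\ref{Zprime}),
\[
Z'_v-Z_v\preceq t_v:=m_v+\alpha_v*\sum_{k\geq1}\beta_v^k\,.
\]
From (\ref{rooted}) and (\ref{beta}) we get
\begin{equation}\label{tbound}
|t_v|\leq(1+16M\mu)\,|m_v|\leq2|m_v|\,,\qquad|t|\leq(1+64M\mu)\,\mu\leq2\mu\,.
\end{equation}
Together with (\ref{mbound}), this proves the last assertion of the lemma.

\medskip\noindent\emph{Step 3: The new commutators.}

By Lemma \ref{identity} and (\ref{rules}),
\begin{equation}\label{aa}
[a_u,a_v]\preceq8\,m_u*m_v\,.
\end{equation}
Suppose that $Y$ is an operator with $[a_u,Y]\preceq\phi$, where $\phi$ is rooted at $u$. Then
\[
[b_u,Y]=-a_u[a_u,Y]-[a_u,Y]a_u\preceq2\,\alpha_u*\phi\,.
\]
Applying the Leibniz rule to (\ref{Zprime}), we conclude that
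\begin{equation}\label{leibniz}
[Z'_u,Y]\preceq s_u*\phi\,,\qquad s_u:=\sum_{k\geq0}\beta_u^k+2\,\alpha_u^2*\sum_{k\geq1}k\,\beta_u^{k-1}\,.
\end{equation}
We have $|\sum_u\beta_u^0|\leq e^\kappa\leq M$. Hence (\ref{rooted}) and (\ref{beta}) give $|s|\leq100M^3$.

We apply (\ref{leibniz}) first with $Y=a_v$, using (\ref{aa}). We then apply it with $v$ in place of $u$ and $Y=Z'_u$. The result is
\[
[Z'_u,Z'_v]\preceq\tilde f_{uv}:=8\,s*\big(s*(m_u*m_v)\big)\,.
\]
This weight is rooted at $u$ and $v$. Its sum over $u$ is $\tilde f_v=8\,s*(s*(m*m_v))$. Three applications of (\ref{bilinear}) yield
\begin{equation}\label{ftilde}
\|\tilde f_v\|_{\kappa-6\sigma}\leq8L^3|s|^2\mu\,|m_v|\,,\qquad\|\tilde f\|_{\kappa-6\sigma}\leq8L^3|s|^2\mu^2\,.
\end{equation}

\noindent\emph{Step 4: Passing from $U$ to $U'$.}

Let $U'(y)$ be the product (\ref{U}) formed with $Z'$, and let $B_v:=U'(y_{\leq v})U(y_{\leq v})^*$. Then $B_0=1$ and
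\[
B_v=B_{v-1}\,G'_v\,,\qquad G'_v:=U(y_{<v})\,(Z'_vZ_v)^{y_v}\,U(y_{<v})^*\,.
\]
Hence $U'(y)=G'_1\cdots G'_n\,U(y)$. Since $Z'_vZ_v-1=(Z'_v-Z_v)Z_v$, we have $G'_v-1\prec t_v*z_v$. By (\ref{rooted}) and (\ref{tbound}),
\[
\Big|\sum_vt_v*z_v\Big|\leq4M\mu\leq\frac1{4L}\,.
\]
We apply Lemma \ref{circuit} at the decay rate $\kappa-6\sigma$. It gives a map $\T'$ such that $O\preceq\phi$ implies $U'(y)OU'(y)^*\prec\T'\phi$ for all $y$. Thus $Z'$ is controlled by
\[
z'_v:=\T'(z_v+t_v)\,,\qquad f'_{uv}:=\T'\tilde f_{uv}\,.
\]
We obtain $\|z'\|_{\kappa'}\leq2(M+2\mu)\leq4M$. By (\ref{mbound}) and (\ref{ftilde}), the other two bounds in (\ref{newbounds}) hold with $64\cdot10^4L^5M^8$ in place of $\Gamma$. This completes the proof.
\end{proof}

\subsection{Convergence, and proof of the main result}

\begin{thm}\label{rounding}
For every $\Delta\geq1$ and $\kappa>0$ there are constants $\eps_0>0$ and $C$ with the following property. Let $p_v$ be projections satisfying (\ref{graph}) on a finite graph of degree at most $\Delta$, numbered as in Sect.~\ref{formal}. Suppose that
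\[
\eps_v:=\sum_u\|[p_u,p_v]\|\leq\eps_0\qquad\text{for all }v\,.
\]
Then there are mutually commuting projections $q_v$ such that:
\begin{enumerate}
\item[(a)] $q_v=p_v+\sum_{S\ni v}q_{v,S}$, where $S$ runs over clusters, $q_{v,S}\in\A_S$ is self-adjoint, and
\[
\sum_{S\ni v}e^{\kappa|S|}\,\|q_{v,S}\|\leq C\eps_v\,.
\]
\item[(b)] If $p_u\psi=0$ for all $u\geq v$, then $q_u\psi=0$ for all $u\geq v$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Initial step.} Let $Z_v^{(0)}:=1-2p_v$. By our choice of numbering, $U(y)$ is a product of $\Delta+1$ layers, each consisting of commuting reflections. If we conjugate an element of $\A_S$ by one layer, all factors cancel except those in $S$ or adjacent to $S$. Thus $U(y)\A_SU(y)^*\subset\A_{S'}$, where $S'$ is the neighborhood of $S$ of radius $\Delta+1$.

Let $N_v$ be the ball of radius $\Delta+2$ around $v$, and put $\nu:=(\Delta+1)^{\Delta+2}$. Each $N_v$ has at most $\nu$ elements, and each vertex lies in $N_v$ for at most $\nu$ values of $v$. Let $z^{(0)}_v$ be the indicator function of the single cluster $N_v$. Then $Z^{(0)}$ is controlled by $z_v^{(0)}$ and $f^{(0)}_{uv}:=4\|[p_u,p_v]\|\,z^{(0)}_v$. With $M_0:=\nu e^{(\kappa+1)\nu}$, we have
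\[
\|z^{(0)}\|_{\kappa+1}\leq M_0\,,\qquad\|f^{(0)}_v\|_{\kappa+1}\leq4M_0\eps_v\,,\qquad\|f^{(0)}\|_{\kappa+1}\leq\eta_0:=4M_0\eps_0\,.
\]

\emph{Induction step.} At step $j\geq0$ we use Lemma \ref{onestep} with
\[
\kappa_j:=\kappa+2^{-j}\,,\qquad\sigma_j:=2^{-j}/14\,,\qquad M_j:=4^jM_0\,.
\]
Then $\kappa_j-7\sigma_j=\kappa_{j+1}$, and the constant of that lemma is $\Gamma_j=2^{24j}\Gamma_0$. Here $\Gamma_0$ depends only on $\Delta$ and $\kappa$. We define $\eta_{j+1}:=\Gamma_j\eta_j^2$, so that
\[
\Gamma_{j+1}\eta_{j+1}=2^{24}\,(\Gamma_j\eta_j)^2\,.
\]
We choose $\eps_0$ such that $\Gamma_0\eta_0=2^{-25}$. Then $\Gamma_j\eta_j\leq2^{-25}$ for all $j$. The lemma therefore applies at every step. It produces families $Z^{(j)}$ with $\|f^{(j)}\|_{\kappa_j}\leq\eta_j\to0$ and
\[
\Gamma_{j+1}\|f_v^{(j+1)}\|_{\kappa_{j+1}}\leq\tfrac12\,\Gamma_j\|f_v^{(j)}\|_{\kappa_j}\,.
\]
Consequently, the majorants $t_v^{(j)}$ of $Z^{(j+1)}_v-Z^{(j)}_v$ satisfy
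\[
\sum_{j\geq0}\|t_v^{(j)}\|_\kappa\leq2\Gamma_0\|f^{(0)}_v\|_{\kappa+1}\leq8\Gamma_0M_0\,\eps_v\,.
\]

\emph{The limit.} It follows that $Z^{(j)}_v$ converges to a reflection $Z_v^{(\infty)}$, and that $Z_v^{(\infty)}-Z_v^{(0)}\prec\sum_jt_v^{(j)}$. The limits commute, because $\|[Z_u^{(j)},Z_v^{(j)}]\|\leq\eta_j$. We set $q_v:=(1-Z_v^{(\infty)})/2$. Replacing each term in the expansion of $q_v-p_v$ by its self-adjoint part, we obtain (a). Statement (b) follows from Remark \ref{triangular}.
\end{proof}

Theorem \ref{rounding} moves each projection by a small amount, but the total change of the Hamiltonian is extensive. It is therefore not automatic that no new ground states appear. We exclude them one constraint at a time, using (b).

\begin{proof}[Proof of the Theorem of Sect.~1.2]
Let $A_v$, $p_v$ and $\eps$ be as in Sect.~\ref{blocks}. Let $\eps_0$ and $C$ be the constants of Theorem \ref{rounding} for $\Delta=\Delta_d$. Since $\gamma_\ell\leq1$, hypothesis (\ref{hyp}) implies that $\ell\geq\sqrt K$. It also implies that $\eps\leq8g^2(g+1)^2r^2/K$. We choose $K$ so large that
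\[
\ell\geq2(g+1)r\,,\qquad\Delta_d\,\eps\leq\min\Big\{\eps_0,\ \frac12,\ \frac1{2C}\Big\}\,.
\]
By Lemma \ref{block}, $\eps_v\leq\Delta_d\,\eps$. Theorem \ref{rounding} then gives commuting projections satisfying (\ref{tails}), and this proves (ii). Each $p_v$ is a real polynomial in $H_{A_v}$. Hence $q_v$ and $q_{v,S}$ lie in the real algebra generated by $1$ and the $h_j$, which proves (iii).

To prove (i), define
\[
E_v:=\bigcap_{u\geq v}\ker p_u\,,\qquad F_v:=\bigcap_{u\geq v}\ker q_u\,.
\]
By Theorem \ref{rounding}(b), $E_v\subset F_v$. We show by downward induction that $E_v=F_v$. For $v=n+1$, both are the whole Hilbert space. Assume that $E_{v+1}=F_{v+1}$, and suppose that $\psi\in F_v$ is a unit vector orthogonal to $E_v$. Then $p_u\psi=0$ for $u>v$, and $q_v\psi=0$. Using (\ref{subgap}) with $W=\{v,\dots,n\}$, and then (\ref{tails}), we find
\[
\frac12\leq\Big\langle\psi,\sum_{u\geq v}p_u\,\psi\Big\rangle=\|p_v\psi\|^2=\|(p_v-q_v)\psi\|^2\leq\frac14\,.
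\]
This is impossible, so $E_v=F_v$. In particular, $\ker\widehat H=F_1=E_1$. By (C1), every $X_j$ lies in some $A_v$, and therefore $E_1=\ker H$.

Finally, each $X_j$ lies in at most $\Delta_d+1$ of the regions. By (\ref{localgap}) and (\ref{subgap}),
\[
(\Delta_d+1)\,H\geq\sum_vH_{A_v}\geq\gamma_\ell\sum_vp_v\geq\frac{\gamma_\ell}{2}\,(1-\Pi_\Lambda)\,.
\]
By (i), we also have $\widehat H\geq1-\Pi_\Lambda$. These two inequalities give (iv).
\end{proof}

\section{Almost commuting Hamiltonians, and two spin chains}\label{applications}

\subsection{Rounding terms that are not projections}

A $k$-body term acting on sites of dimension $N$ has at most $N^k$ distinct eigenvalues. This is the only feature of the individual terms that we need.

\begin{thm}\label{hermitian}
For all $\Delta,D\geq1$ and $\kappa>0$ there is a constant $C'$ with the following property. Let $h_i$ be self-adjoint operators indexed by the vertices of a finite graph of degree at most $\Delta$, each with at most $D$ distinct eigenvalues. Suppose that $\|[h_i,h_j]\|\leq\eps$ for adjacent $i,j$, and that $[h_i,h_j]=0$ otherwise. Then there are mutually commuting self-adjoint operators
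\[
\widehat h_i=h_i+\sum_{S\ni i}h_{i,S}\,,\qquad\sum_{S\ni i}e^{\kappa|S|}\,\|h_{i,S}\|\leq C'\sqrt\eps\,,
\]
where $S$ runs over clusters, and $h_{i,S}$ lies in the algebra generated by $1$ and the $h_j$, $j\in S$.
\end{thm}

\begin{proof}
We may assume that $\eps>0$. Write
\[
h_i=\lambda_i+\sum_a\omega_{ia}\,p_{ia}\,.
\]
Here $\lambda_i$ is the lowest eigenvalue of $h_i$, $\omega_{ia}>0$ is the width of the $a$-th gap in its spectrum, and $p_{ia}$ is the spectral projection for the part of the spectrum above that gap. For self-adjoint $Y$,
\[
p_{ia}Y(1-p_{ia})=\int_0^\infty e^{-th_i}\,p_{ia}\,[h_i,Y]\,(1-p_{ia})\,e^{th_i}\,dt\,.
\]
Hence $\|[p_{ia},Y]\|=\|p_{ia}Y(1-p_{ia})\|\leq\|[h_i,Y]\|/\omega_{ia}$. Using this twice, we get
\begin{equation}\label{sylvester}
\|[p_{ia},p_{jb}]\|\leq\frac{\eps}{\omega_{ia}\,\omega_{jb}}\,.
\end{equation}

Let $\eps_0$ and $C$ be the constants of Theorem \ref{rounding} for degree $\Delta D$, and put $\omega:=(\Delta D\eps/\eps_0)^{1/2}$. We keep only the pairs $(i,a)$ with $\omega_{ia}\geq\omega$. We declare $(i,a)$ and $(j,b)$ adjacent if $i$ and $j$ are adjacent. This graph has degree at most $\Delta D$, and (\ref{graph}) holds. By (\ref{sylvester}),
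\[
\eps_{(i,a)}\leq\frac{\Delta D\eps}{\omega_{ia}\,\omega}\leq\eps_0\,.
\]
Let $q_{ia}$ be the commuting projections given by Theorem \ref{rounding}, and set
\[
\widehat h_i:=\lambda_i+\sum_{a:\ \omega_{ia}\geq\omega}\omega_{ia}\,q_{ia}\,.
\]
A cluster of pairs projects onto a cluster of the original graph, of no larger size. We assign the discarded terms to the cluster $\{i\}$. The weighted sum in the statement is then at most
\[
e^\kappa D\omega+\sum_{a:\ \omega_{ia}\geq\omega}\omega_{ia}\,C\eps_{(i,a)}\leq e^\kappa D\omega+\frac{C\Delta D^2\eps}{\omega}\,,
\]
which is a constant times $\sqrt\eps$.
\end{proof}

An error of order $\sqrt\eps$ is unavoidable, as noted in \cite{FNP}. Indeed, the qubit operators $\sqrt{\eps/2}\,\sigma^x$ and $\sqrt{\eps/2}\,\sigma^z$ have a commutator of norm $\eps$. Perturbing each of them by $o(\sqrt\eps)$ changes the commutator only by $o(\eps)$.

\subsection{The AKLT chain and the Heisenberg ferromagnet}\label{sharp}

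Let $q_v$ be any commuting projections, and let $P=\prod_v(1-q_v)$. For operators $O,O'$ of norm at most one,
\begin{equation}\label{correl}
\|POO'P-POPO'P\|\leq\sum_v\min\big\{\|[q_v,O]\|,\ \|[q_v,O']\|\big\}\,.
\end{equation}
To see this, write $P=P_1P_2$, where $P_1$ collects the factors for which the minimum is attained by $O$. Then $\|POP_1-PO\|\leq\|[O,P_1]\|$ and $\|P_2O'P-O'P\|\leq\|[O',P_2]\|$, and (\ref{correl}) follows.

The AKLT chain satisfies (\ref{hyp}) for large $\ell$. On a ring, its ground state is unique, and the correlation $\langle S^z_0S^z_x\rangle$, $x\geq1$, tends to $\frac43(-\frac13)^x$ as the ring grows, while $\langle S_x^z\rangle=0$ \cite{AKLT}. Consider commuting parent Hamiltonians with a bounded number of projections centered at each site. Suppose that each projection commutes up to $F(s)$, uniformly in the size of the ring, with single-site operators of norm one at distance $s$ from its center. Then (\ref{correl}) gives $\sum_{s\geq x/2}F(s)\geq\mathrm{const}\cdot3^{-x}$. Thus the tails cannot decay faster than every exponential. In particular, they cannot be removed.

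Next, consider the open spin-$\frac12$ Heisenberg ferromagnet, whose terms are the singlet projections on neighboring sites. Its gap on an interval of $N$ sites is $1-\cos(\pi/N)$. Hence $\gamma_\ell\geq c'\ell^{-2}$ for all $\ell$, with a numerical constant $c'>0$. Take $N$ even, $O=\sigma^z_1$ and $O'=\sigma_N^z$. In the ground state of zero magnetization, the operator on the left side of (\ref{correl}) has expectation $-1/(N-1)$. If the conclusion of the Theorem held at a fixed $\ell$, the right side would be exponentially small in $N$. Therefore (\ref{hyp}) cannot be weakened to $\gamma_\ell\geq K\ell^{-a}$ for any $a>2$.

\appendix
\section{Appendix}\label{app}

The first lemma is a version, in any dimension, of the planar cover used in \cite{KLRS}.

\begin{lem}\label{cover}
There is a constant $\Delta_d$, depending only on $d$, such that for every $\Lambda$ and $\ell$ there are unions of cells $A_v$ satisfying (C1)--(C3).
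\end{lem}

\begin{proof}
The cells form a box or a torus $\Lambda'$, which we equip with its own $\ell^\infty$-distance. Two sites at distance at most $\ell$ lie in cells at distance at most $1$.

Put $\rho:=2\cdot4^d$. Let $I\subset\Lambda'$ be a maximal set whose points have mutual distances greater than $\rho$. For $i\in I$, define
\[
\varphi_i(x):=\max\{0,\,2\rho-\dist(x,i)\}\,,\qquad x\in\Lambda'\,.
\]
By maximality, $\max_i\varphi_i(x)\geq\rho$. A ball of radius $2\rho$ is covered by $4^d$ sets of diameter at most $\rho$, so at most $4^d$ of the numbers $\varphi_i(x)$ are nonzero. List the nonzero values in decreasing order, followed by a zero. Two consecutive entries must differ by at least $2$. Let $\tau(x)\subset I$ be the nonempty set of indices preceding the first such drop. Then
\begin{equation}\label{drop}
\varphi_i(x)>0\quad\text{and}\quad\varphi_i(x)-\varphi_j(x)\geq2\qquad\text{for }i\in\tau(x),\ j\notin\tau(x)\,.
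\end{equation}

If $\dist(x,y)\leq1$, then one of the sets $\tau(x),\tau(y)$ contains the other. Otherwise we could choose $i\in\tau(x)\setminus\tau(y)$ and $j\in\tau(y)\setminus\tau(x)$. By (\ref{drop}), the function $\varphi_i-\varphi_j$ would change by at least $4$ between $x$ and $y$, although it is $2$-Lipschitz.

Let $V$ be the set of values of $\tau$, and let $A_v$ be the union of all cells $x$ with $\tau(x)\subset v$. The cells met by a set of diameter at most $\ell$ have labels that are totally ordered by inclusion. The set is contained in $A_v$, where $v$ is the largest of these labels. This proves (C1).

Next, suppose that $x$ is a cell of $A_u\setminus A_v$, that $y$ is a cell of $A_v\setminus A_u$, and that $\dist(x,y)\leq1$. By symmetry we may assume that $\tau(x)\subset\tau(y)$. Since $\tau(y)\subset v$, the cell $x$ belongs to $A_v$, a contradiction. This proves (C2).

Finally, choose cells $x_v$ with $\tau(x_v)=v$. By (\ref{drop}), all cells of $A_v$ lie within distance $4\rho$ of $x_v$. If $A_u$ meets $A_v$, then $\dist(x_u,x_v)\leq8\rho$. Thus (C3) holds with $\Delta_d:=2(16\rho+1)^d$.
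\end{proof}

In the remaining lemmas, $0<\sigma\leq\min\{1,\kappa\}$, and $L$ is given by (\ref{L}). For clusters $T,T'$, we write $T\sim T'$ if $T\cup T'$ is a cluster. In that case $T'$ contains one of the at most $(\Delta+1)|T|$ vertices in $T$ or adjacent to $T$. Hence every weight $m$ satisfies
\begin{equation}\label{touch}
\sum_{T'\sim T}e^{\kappa|T'|}m(T')\leq(\Delta+1)\,|T|\,\|m\|_\kappa\,.
\end{equation}

\begin{lem}\label{products}
The bounds (\ref{bilinear}) and (\ref{rooted}) hold.
\end{lem}

\begin{proof}
We use that $|T\cup T'|\leq|T|+|T'|$, and that a vertex $u\in T\cup T'$ lies in $T$ or in $T'$. In (\ref{bilinear}), by (\ref{touch}), the terms with $u\in T$ contribute at most
\[
\sum_{T\ni u}e^{(\kappa-\sigma)|T|}m(T)\,(\Delta+1)|T|\,\|m'\|_\kappa\leq\frac{\Delta+1}{\sigma}\,\|m\|_\kappa\|m'\|_\kappa\,.
\]
The terms with $u\in T'$ obey the same bound. The first inequality in (\ref{rooted}) is immediate. In the second, the terms with $u\in T$ contribute at most
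\[
\sum_v\sum_{T\ni u}e^{\kappa|T|}m_v(T)\,\|m'_v\|_\kappa\leq\|m\|_\kappa\|m'\|_\kappa\,,
\]
and so do the terms with $u\in T'$.
\end{proof}

The last lemma controls conjugation by an ordered product of arbitrarily many unitaries close to the identity. Its proof uses the usual tree estimate of cluster expansions, under a condition of the type introduced in \cite{KP}.

\begin{lem}\label{circuit}
Let $w_v$ be weights rooted at $v$, with $\|w\|_\kappa\leq1/(4L)$. Then there is a linear map $\T$ from weights to weights, which preserves roots and satisfies
\[
\|\T m\|_{\kappa-\sigma}\leq2\,\|m\|_\kappa\,,
\]
with the following property. If $G_v$ are unitaries with $G_v-1\prec w_v$, and $B=G_1\cdots G_n$, then $O\prec m$ implies $BOB^*\prec\T m$. The same statement holds for the order $B=G_n\cdots G_1$.
\end{lem}

\begin{proof}
We have
\[
G_vOG_v^*=O+[G_v-1,O]+[G_v-1,O]\,(G_v-1)^*\,.
\]
Since $w_v$ is rooted at $v$, we also have $w_v*(w_v*m)\leq(w_v*w_v)*m$. Hence (\ref{rules}) gives
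\[
G_vOG_v^*\prec m+k_v*m\,,\qquad k_v:=2w_v+2\,w_v*w_v\,.
\]
By (\ref{rooted}), $\|k\|_\kappa\leq4\|w\|_\kappa\leq1/L$. We define $\T$ as the composition of the maps $m\mapsto m+k_v*m$, in the order in which the conjugations are performed. It remains to bound its norm.

Each $k_v$ occurs at most once in any term of $\T m$. Therefore
\[
(\T m)(S)\leq\sum_{j\geq0}\frac1{j!}\sum_{T_0\cup\dots\cup T_j=S}m(T_0)\,k(T_1)\cdots k(T_j)\,.
\]
For a weight $\xi$, define
\[
(\mathcal C\xi)(S):=\sum_{j\geq1}\frac1{j!}\sum_{T_1\cup\dots\cup T_j=S}\xi(T_1)\cdots\xi(T_j)\,.
\]
For $\lambda>0$, keeping only the terms linear in $\lambda$ shows that $\lambda\,\T m\leq\mathcal C(k+\lambda m)$. For $m\neq0$ we take $\lambda=1/(L\|m\|_\kappa)$. It then suffices to prove that
\begin{equation}\label{tree}
\|\xi\|_\kappa\leq\frac2L=\frac{\sigma}{\Delta+1}\qquad\Longrightarrow\qquad\|\mathcal C\xi\|_{\kappa-\sigma}\leq\|\xi\|_\kappa\,.
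\end{equation}

Suppose that the union of $T_1,\dots,T_j$ is a cluster containing $u$. Then one of the $T_i$ contains $u$, and the graph on $\{1,\dots,j\}$ defined by $\sim$ has a spanning tree. With $\bar\xi(T):=e^{(\kappa-\sigma)|T|}\xi(T)$, it follows that
\[
\sum_{S\ni u}e^{(\kappa-\sigma)|S|}(\mathcal C\xi)(S)\leq\sum_{T_0\ni u}\bar\xi(T_0)\,\Phi(T_0)\,,
\]
where
\[
\Phi(T_0):=\sum_{j\geq0}\frac1{j!}\ \sum_{\text{trees on }\{0,\dots,j\}}\ \sum_{T_1,\dots,T_j}\ \prod_{\text{edges }\{a,b\}}\mathbf 1[T_a\sim T_b]\ \prod_{a=1}^j\bar\xi(T_a)\,.
\]
Let $\Phi_i$ be the part of this sum in which every vertex of the tree is within distance $i$ of $0$. Then $\Phi_0=1$. Splitting a tree into the branches attached to $0$, we get
\[
\Phi_{i+1}(T)=\exp\Big(\sum_{T'\sim T}\bar\xi(T')\,\Phi_i(T')\Big)\,.
\]
By (\ref{touch}) and induction, $\Phi_i(T)\leq e^{\sigma|T|}$ for all $i$. Hence $\Phi(T)\leq e^{\sigma|T|}$, which proves (\ref{tree}).
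\end{proof}

\begin{thebibliography}{ALLNY}

\bibitem[ALLNY]{ALLNY} H.~Abdul-Rahman, M.~Lemm, A.~Lucia, B.~Nachtergaele, A.~Young, \emph{A class of two-dimensional AKLT models with a gap}, Contemp. Math. 741 (2020); arXiv:1901.09297.

\bibitem[AKLT]{AKLT} I.~Affleck, T.~Kennedy, E.~H.~Lieb, H.~Tasaki, \emph{Valence bond ground states in isotropic quantum antiferromagnets}, Commun. Math. Phys. 115 (1988), 477.

\bibitem[An]{An} A.~Anshu, \emph{Improved local spectral gap thresholds for lattices of finite size}, Phys. Rev. B 101 (2020), 165104.

\bibitem[AAV]{AAV} A.~Anshu, I.~Arad, T.~Vidick, \emph{Simple proof of the detectability lemma and spectral gap amplification}, Phys. Rev. B 93 (2016), 205142.

\bibitem[Ar]{Ar} I.~Arad, \emph{A note about a partial no-go theorem for quantum PCP}, Quantum Inf. Comput. 11 (2011), 1019.

\bibitem[BHM]{BHM} S.~Bravyi, M.~B.~Hastings, S.~Michalakis, \emph{Topological quantum order: stability under local perturbations}, J. Math. Phys. 51 (2010), 093512.

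\bibitem[CRSV]{CRSV} R.~Chao, B.~W.~Reichardt, C.~Sutherland, T.~Vidick, \emph{Overlapping qubits}, Proc. ITCS 2017.

\bibitem[FNP]{FNP} I.~Faisal, A.~Natarajan, A.~Poremba, \emph{Rounding almost commuting Hamiltonians}, arXiv:2605.26096.

\bibitem[FNW]{FNW} M.~Fannes, B.~Nachtergaele, R.~F.~Werner, \emph{Finitely correlated states on quantum spin chains}, Commun. Math. Phys. 144 (1992), 443.

\bibitem[FP]{FP} J.~Fr\"ohlich, A.~Pizzo, \emph{Lie-Schwinger block-diagonalization and gapped quantum chains}, Commun. Math. Phys. 375 (2020), 2039.

\bibitem[GH]{GH} D.~Gosset, Y.~Huang, \emph{Correlation length versus gap in frustration-free systems}, Phys. Rev. Lett. 116 (2016), 097202.

\bibitem[GKR]{GKR} K.~Grove, H.~Karcher, E.~A.~Ruh, \emph{Jacobi fields and Finsler metrics on compact Lie groups with an application to differentiable pinching problems}, Math. Ann. 211 (1974), 7.

\bibitem[HW]{HW} M.~B.~Hastings, X.-G.~Wen, \emph{Quasiadiabatic continuation of quantum states: the stability of topological ground-state degeneracy and emergent gauge invariance}, Phys. Rev. B 72 (2005), 045141.

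\bibitem[KL]{KL} M.~J.~Kastoryano, A.~Lucia, \emph{Divide and conquer method for proving gaps of frustration free Hamiltonians}, J. Stat. Mech. (2018), 033105.

\bibitem[Ka]{Ka} D.~Kazhdan, \emph{On $\varepsilon$-representations}, Israel J. Math. 43 (1982), 315.

\bibitem[KLRS]{KLRS} I.~H.~Kim, T.-C.~Lin, D.~Ranard, B.~Shi, \emph{Strict area law implies commuting parent Hamiltonian}, arXiv:2404.05867.

\bibitem[KP]{KP} R.~Koteck\'y, D.~Preiss, \emph{Cluster expansion for abstract polymer models}, Commun. Math. Phys. 103 (1986), 491.

\bibitem[SPC]{SPC} N.~Schuch, D.~P\'erez-Garc\'ia, I.~Cirac, \emph{Classifying quantum phases using matrix product states and projected entangled pair states}, Phys. Rev. B 84 (2011), 165139.

\bibitem[ZLB]{ZLB} C.~Zhang, M.~Levin, S.~Bachmann, \emph{Vanishing Hall conductance for commuting Hamiltonians}, Phys. Rev. B 105 (2022), L081103; arXiv:2107.10316.

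\end{thebibliography}
\end{document}
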